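\documentclass[11pt]{amsart}
\usepackage{amssymb, latexsym, enumerate}

\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}

\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Rmk}[equation]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[Multiple Dirichlet Series of Affine Type $E$]
{Multiple Dirichlet Series of Affine Type $E$ \\ and the Eighth Moment of Dirichlet $L$-functions \\ over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fourier coefficients of Eisenstein series on affine Kac-Moody groups are expected to be multiple Dirichlet series with an affine Weyl group of functional equations. Their arithmetic applications depend on a continuation that the functional equations alone do not provide. We attach a multiple Dirichlet series over $\mathbb F_q(T)$ to each of $E_6^{(1)}$, $E_7^{(1)}$ and $E_8^{(1)}$, and express it as an explicit sum over the Weyl group times a function of one variable. This continues it to the whole Tits cone. As an application we obtain, for every $q$, a complete asymptotic expansion of the eighth moment of Dirichlet $L$-functions, averaged over moduli and with a correction weight on the imprimitive characters.
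\end{abstract}

\maketitle

\section*{Introduction}

Eisenstein series transfer their analytic properties to the Dirichlet series in their Fourier expansions. One studies them on Kac-Moody groups in the hope of reaching Dirichlet series that reductive groups do not reach. Following H. Garland \cite{Ga}, K.-H. Lee and P. Lombardo \cite{LL} constructed Eisenstein series on affine Kac-Moody groups over function fields. They showed that the constant term is meromorphic on a half-space, the Tits cone, and has a functional equation for each element of the affine Weyl group. That constant term involves only the zeta function of the field.

Richer series were proposed by Bump, Friedberg and Hoffstein \cite{BFH}, who observed that high moments of $L$-functions lead to multiple Dirichlet series with infinite groups of functional equations. Such series were constructed for symmetrizable root systems in \cite{LZ}. Continuing them to the Tits cone is difficult; see \cite{PW} for a recent account. In the affine case the Weyl group fixes the null root $\delta$, so the functional equations give nothing in the direction that matters. Over $\mathbb F_q(T)$, continuations of quadratic series were obtained by Bucur and Diaconu \cite{BD}, Whitehead \cite{Wh}, and Diaconu, Pa\c sol and Popa \cite{DPP}. The last paper treats $D_4^{(1)}$ and gives a complete expansion of a weighted fourth moment of quadratic $L$-functions. All of these series belong to metaplectic covers.

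In this paper we treat $E_6^{(1)}$, $E_7^{(1)}$ and $E_8^{(1)}$, using series that contain no residue symbols. Let $F=\mathbb F_q(T)$, where $q$ is any prime power, and let $(n_1,n_2,n_3)$ be $(3,3,3)$, $(4,4,2)$ or $(6,3,2)$, respectively. Our series $Z^*(x)$ counts solutions of $p_1+p_2+p_3=0$ in binary forms, together with a factorization of each $p_a$ into $n_a$ factors. It has a correction at the common divisors of the $p_a$, and finitely many boundary terms (Definition \ref{def-Z}). There is one variable $x_i=x^{\alpha_i}$ for each simple root. Let $\alpha_0$ and $\omega_0$ be the simple root and the fundamental weight of the trivalent node, $\hat W$ the Weyl group, and $D(x)$ the Weyl-Kac denominator.

\begin{Thm}\label{thm-main}
With $\Lambda=\rho-2\omega_0$, we have
\begin{equation}\label{eqn-main}
Z^*(x)=\m(x^\delta)\,\Omega(x),\qquad
\Omega(x)=\frac{q}{D(x)}\sum_{w\in\hat W}\sgn(w)\,\frac{x^{\Lambda-w\Lambda}}{1-qx^{w\alpha_0}}.
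\end{equation}
Here $\m(y)$ is meromorphic for $|y|<1$, satisfies $\m(0)=1$, and has no zeros or poles except where $qy^n=1$ for some $n\ge1$. Thus $Z^*$ continues meromorphically to $\{|x^\delta|<1\}$ and satisfies functional equations under $\hat W$. It has a simple pole along $qx^\beta=1$ for every real root $\beta$, and $|x^\delta|=1$ is a natural boundary.
\end{Thm}

The series of type $E_7^{(1)}$ contains the eighth moment. For an effective divisor $\n\neq0$ of $F$, let $\mathfrak X_\n$ be the compact group of unitary id\`ele class characters with conductor at most $\n$, with Haar probability measure $d\chi$. Integrating over $\mathfrak X_\n$ averages over the ray class characters modulo $\n$ and over the critical line. We write $L(s,\chi)$ for the complete $L$-function. In \eqref{eqn-weight} we define weights $c_\n(\chi)$. They are products of local factors, and $c_\n(\chi)=1$ whenever $\chi$ has conductor exactly $\n$.

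\begin{Thm}\label{thm-eight}
For every $q$ there are functions $P_1,P_2,\dots$, with $P_k(n)$ a polynomial on each residue class modulo $k$, such that for all $K\ge1$ and $\theta>1/(K+1)$,
\[
\sum_{\deg\n=n}\ \int_{\mathfrak X_\n}|L(\tfrac12,\chi)|^8\,c_\n(\chi)\,d\chi
=\sum_{k=1}^Kq^{n/k}P_k(n)+O_{q,K,\theta}(q^{\theta n}).
\]
The polynomial $P_1$ has degree $16$ and a positive leading coefficient.
\end{Thm}

The family has about $q^{2n}$ members and the main term has size about $q^n$, so the expansion reaches the level of square-root cancellation. The degree $16$ is the one predicted in \cite{CFKRS}. Over $\mathbb Q$, the sixth moment of this family was evaluated with a power saving in \cite{CIS}. The leading term of the eighth moment was found under the Generalized Riemann Hypothesis in \cite{CL} and unconditionally in \cite{CLMR}, with a logarithmic saving. Over function fields, the cohomological methods of \cite{Katz, Sa} require $q$ to be large. We know of no earlier power saving for an eighth moment of this family that holds for every $q$.

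The results have two limitations. As in \cite{DPP}, the field is rational and the moment is weighted, and we do not remove either restriction (see Remark \ref{rmk-genus}). Also, we expect $Z^*$ to be a subregular Fourier coefficient of the Eisenstein series of \cite{LL}, by analogy with \cite{JR}, but we neither prove nor use this.

Several ideas are borrowed. Local factors were constructed by Weyl group averaging in \cite{CG}. Determining an affine series from a residue is the strategy of \cite{BD,Wh}, and affine functional equations are read as ellipticity in \cite{Kap}. The reflection on the short arm of $E_7^{(1)}$ is the switch to the complementary divisor used in \cite{CIS}. The role of the trivalent node is analogous to that of middle convolution for star-shaped quivers \cite{CB}.

Section 1 fixes notation for the root systems. In Section 2 we construct the local factors, and in Section 3 we calculate their residues and normalize them. Section 4 defines $Z^*$ and proves its functional equations. Theorem \ref{thm-main} is proved in Section 5. Section 6 contains an application to ternary divisor sums and the proof of Theorem \ref{thm-eight}. Two lemmas on convergence are in the appendix.

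\section{Affine Root Systems of Type $E$}

In this section we collect the facts about root systems that we need. Our reference is \cite{Kac}.

\subsection{Notation}

Let $I=\{0\}\cup\{(a,m) \mid 1\le a\le3,\ 1\le m<n_a\}$. Join $0$ to each $(a,1)$, and $(a,m)$ to $(a,m+1)$. This is the Dynkin diagram of $E_l^{(1)}$ with $l=6,7,8$. Let $Q$ be the root lattice, with $(\alpha_i,\alpha_i)=2$. Let $\Delta$ be the set of \emph{real} roots and $\Delta_+$ the set of positive real roots. The null root is $\delta=\sum d_i\alpha_i$, where $d_0=3,4,6$ and $h=\sum d_i=12,18,30$. We write $\omega_i$ for the fundamental weights, $\rho$ for their sum, and $s_i$ for the simple reflections. The \emph{level} of a weight $\lambda$ is $(\lambda,\delta)$.

For $\beta=\sum k_i\alpha_i$, put $x^\beta=\prod x_i^{k_i}$, and set
\[ y=x^\delta,\qquad e(\beta)=k_0,\qquad e'(\beta)=k_{1,1}+k_{2,1}+k_{3,1}. \]
The reflection $s_0$ changes $(e,e')$ to $(e'-e,e')$. We call $x_i$ and $s_i$ for $i\ne0$ the \emph{arm variables} and \emph{arm reflections}. The group $\hat W$ acts on monomials by $w(x^\beta)=x^{w\beta}$ and on points by $(wx)^\beta=x^{w^{-1}\beta}$. Set
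\[ \mathcal X=\{x\in\C^I \mid |x^\delta|<1\},\qquad \mathcal X^\times=\mathcal X\cap(\C^\times)^I,\qquad \T_y=\{x \mid x^\delta=y\}\quad(0<|y|<1). \]
The denominator identity reads
\[ D(x):=\prod_{\beta\in\Delta_+}(1-x^\beta)\prod_{n\ge1}(1-y^n)^l=\sum_{w\in\hat W}\sgn(w)x^{\rho-w\rho}. \]
We also put $D_t(x)=\prod_{\beta\in\Delta_+}(1-tx^\beta)$.

Deleting a node with $d_i=1$ leaves a finite root system $\mathring\Delta$ containing $\alpha_0$, with root lattice $\mathring Q$. The translations $\tau_\mu$ with $\mu\in\mathring Q$ have finite index in $\hat W$, and $\ell(\tau_\mu)=O(|\mu|)$. If $\lambda$ has level $k$, then
\begin{equation}\label{eqn-trans}
\lambda-\tau_\mu^{-1}\lambda=k\mu+\big(\tfrac k2|\mu|^2-(\lambda,\mu)\big)\delta .
\end{equation}
For $k>0$ it follows that $\sum_wC^{\ell(w)}|x^{\lambda-w\lambda}|$ converges locally uniformly on $\mathcal X^\times$ for every $C$. It also follows that each coordinate of $\lambda-w\lambda$ tends to $+\infty$ with $\ell(w)$.

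\begin{Lem}\label{lem-decay}
Let $v$ be a holomorphic vector-valued function on $\T_y$, and let $k\ge1$. Suppose that on a nonempty compact torus $\mathcal K=\{x\in\T_y \mid |x_i|=r_i\}$ we have
\[ \|v(wx)\|\le C^{\ell(w)}\,|x^{k(\omega_0-w^{-1}\omega_0)}|\ \|v(x)\|\qquad\text{for all }w\in\hat W. \]
Then $v=0$.
\end{Lem}

\begin{proof}
By \eqref{eqn-trans}, on $\tau_\mu\mathcal K$ we have $\|v\|\le\exp(-c|\mu|^2+O(|\mu|))$ with $c>0$. A fixed monomial has size $\exp(O(|\mu|))$ there. Compute a Laurent coefficient of $v$ on $\tau_\mu\mathcal K$ and let $|\mu|\to\infty$.
\end{proof}

\subsection{The Roots Orthogonal to $\alpha_0$}

The roots of $\mathring\Delta$ orthogonal to $\alpha_0$ form a system of type $A_5$, $D_6$ or $E_7$. Its Coxeter number is
\[ h'=6,\ 10,\ 18,\qquad\text{so that}\qquad h'=h-2d_0. \]
Its root lattice is $Q'=\mathring Q\cap\alpha_0^\perp$, since both lattices have discriminant $6,4,2$. Hence the stabilizer $W'$ of $\alpha_0$ in $\hat W$ is the Weyl group of the affine system $\Delta'=\Delta\cap\alpha_0^\perp$.

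\begin{Lem}\label{lem-perp} \hfill
\begin{enumerate}
\item For $\mu\in Q'$, the sum of the roots $\gamma\in\Delta_+$ with $\tau_\mu\gamma<0$ and $(\gamma,\alpha_0)=-1$ is congruent to $d_0\mu$ modulo $\Z\alpha_0+\Z\delta$.
\item For $\Lambda=\rho-2\omega_0$, we have
\[ \sum_{w\in W'}\sgn(w)x^{\Lambda-w\Lambda}=D'(x):=\prod_{\gamma\in\Delta'_+}(1-x^\gamma)\prod_{n\ge1}(1-y^n)^{l-1}. \]
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Pair the sum with $\mu'\in Q'$. The result is $\sum(\gamma,\mu)(\gamma,\mu')$ over the $\gamma\in\mathring\Delta$ with $(\gamma,\alpha_0)=-1$ and $(\gamma,\mu)>0$. Using $\gamma\mapsto-\gamma$ and $\gamma\mapsto s_0\gamma$, this is a quarter of the same sum over all $\gamma\in\mathring\Delta$ not orthogonal to $\alpha_0$. So it equals $\frac14(2h-2h')(\mu,\mu')=d_0(\mu,\mu')$. The elements of $Q$ orthogonal to $Q'$ are those of $\Z\alpha_0+\Z\delta$.

(2) A root $\gamma\in\Delta'_+$ has $e'(\gamma)=2e(\gamma)$, so $(\Lambda,\gamma)=\mathrm{ht}(\gamma)-e'(\gamma)\ge1$. Since $\Lambda$ has level $h'$, it takes the value $1$ on each simple root of $\Delta'$. Now apply the denominator identity for $\Delta'$.
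\end{proof}

\subsection{An Action of the Weyl Group}

Let $t$ be a parameter; it will be the inverse of the size of a residue field. We consider vectors $v=\sum_{i\in I}v_i\mathbf e_i$ whose entries are functions of $x$. With $v_{a,0}=v_0$ and $v_{a,n_a}=0$, define
\[ \lambda_0(v)=-(1+t)v_0+t\sum_av_{a,1},\qquad \lambda_{a,m}(v)=v_{a,m-1}-(1+t)v_{a,m}+tv_{a,m+1}. \]
Put $b(z)=(1-z)/(1-tz)$ and
\[ M_i(z)v=v+b(z)\lambda_i(v)\mathbf e_i,\qquad s_i\cdot v=M_i(x_i)\,s_i(v), \]
where $s_i(v)$ denotes the action on the entries. These are the usual intertwiners \cite{Lu} in the reflection representation of the Hecke algebra.

\begin{Lem}
The operators $v\mapsto s_i\cdot v$ define an action of $\hat W$.
\end{Lem}

\begin{proof}
Let $U_iv=-\lambda_i(v)\mathbf e_i$. Then $U_i^2=(1+t)U_i$. For $i\ne j$ we have $U_iU_jU_i=tU_i$ if $i$ and $j$ are adjacent, and $U_iU_j=0$ otherwise. Hence the relations $M_i(z)M_i(z^{-1})=1$ and, for adjacent nodes, $M_i(z)M_j(zz')M_i(z')=M_j(z')M_i(zz')M_j(z)$ follow from
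\[ b(zz')\big(1-tb(z)b(z')\big)=b(z)+b(z')-(1+t)b(z)b(z'). \]
Both sides of this equal $(1-t)(1-zz')/\big((1-tz)(1-tz')\big)$.
\end{proof}

We call a meromorphic vector $v$ on $\mathcal X$ or on $\T_y$ \emph{admissible} if $D_tv$ is holomorphic and
\begin{equation}\label{eqn-adm}
s_i\cdot v=v\quad(i\ne0),\qquad s_0\cdot v=x_0v.
\end{equation}
If $x^{\omega_0}$ is adjoined as a new variable, \eqref{eqn-adm} says that $x^{\omega_0}v$ is invariant.

\section{Constructing the Local Factors}

We first produce an admissible vector by averaging, and then turn it into a function on the projective line over a local field.

\subsection{The Average}

Let $\Lambda_1=\rho-\omega_0$. This weight is dominant, with stabilizer $\{1,s_0\}$. Define
\begin{equation}\label{eqn-average}
u^\circ=\frac1{D(x)}\sum_{w\alpha_0>0}\sgn(w)\,x^{\Lambda_1-w\Lambda_1}\ w\cdot\big(b(x_0)\mathbf e_0\big).
\end{equation}

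\begin{Prop}\label{prop-average} \hfill
\begin{enumerate}
\item The vector $u^\circ$ is admissible, and $D_tu^\circ$ is holomorphic on $\mathcal X\times\{|t|<1\}$. Its entries lie in $\Z[t][[x]]$.
\item Let $J\subsetneq I$. The coefficient in $u^\circ$ of a monomial in the variables $x_i$, $i\notin J$, is a rational function of the other variables. Its denominator divides $\prod(1-tx^\beta)$, taken over the $\beta\in\Delta_+$ supported on $J$.
\item If the arm variables vanish, then $u^\circ=\mathbf e_0/(1-tx_0)$. If $t=0$, then $u_0^\circ=1$.
\end{enumerate}
\end{Prop}

\begin{proof}
For a reduced word, $w\cdot v=M_{i_1}(x^{\beta_1})\cdots M_{i_r}(x^{\beta_r})w(v)$, where the $\beta_k$ are the positive roots made negative by $w^{-1}$. They are distinct, and differ from $w\alpha_0$. So each term of $D_tDu^\circ$ is holomorphic, has entries in $\Z[t][[x]]$, and is $O(C^{\ell(w)}|x^{\Lambda_1-w\Lambda_1}|)$ on compact sets. The sum therefore converges.

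Since $(1+t)b(x_0)\mathbf e_0=\mathbf e_0-s_0\cdot\mathbf e_0$, the vector $(1+t)x^{-\Lambda_1}Du^\circ$ is an alternating sum over all of $\hat W$. This gives \eqref{eqn-adm}. On $x_i=1$ the reflection $s_i$ acts trivially, so $Du^\circ$ vanishes there. By symmetry it vanishes on every $x^\beta=1$. This proves (1). Only finitely many $w$ contribute to the coefficient in (2), so it is rational, and (1) bounds its denominator.

If the arm variables vanish, only $w=1$ contributes. If $t=0$, then $(w\cdot v)_0=x^{\omega_0-w\omega_0}w(v_0)$, and $u_0^\circ=1$ is the denominator identity.
\end{proof}

For the rest of this section $u=c\,u^\circ$, where $c\in1+ty\Z[t][[y]]$ is arbitrary. We choose $c$ in Section 3. Equation \eqref{eqn-adm} and parts (2) and (3) above hold for $u$ as well.

\subsection{The Local Weights}

Fix an arm $a$. For $1\le j\le n_a$ put $\xi_j=\xi_{a,j}=x_{a,1}\cdots x_{a,j-1}$, so that $\xi_1=1$. Let $z$ be a new variable and $z_j=\xi_jz$. We let $s_{a,1}$ send $z$ to $x_{a,1}z$, and let the other arm reflections fix $z$. Then $s_{a,m}$ interchanges $z_m$ and $z_{m+1}$. Set
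\begin{align*}
\psi_m&=\prod_{j\le m}\frac{t-z_j}{1-z_j},\\
E_m&=t\psi_{m-1}-(1+t)\psi_m+\psi_{m+1}=\frac{(1-t)(z_m-tz_{m+1})}{(1-z_m)(1-z_{m+1})}\,\psi_{m-1}.
\end{align*}
The local weights $\phi_a(k)$ are defined by
\begin{equation}\label{eqn-Phi}
\Phi_a(z)=\sum_{k\ge0}\phi_a(k)z^k=\frac{u_0}{1-z}-\sum_{m=1}^{n_a-1}u_{a,m}\frac{E_m}{1-t}=\frac{N_a(z)}{\prod_{j=1}^{n_a}(1-z_j)} .
\end{equation}
Here $N_a$ is a polynomial of degree less than $n_a$ over $\Z[t][[x]]$, and $\phi_a(0)=N_a(0)=u_0$ for each $a$. By partial fractions,
\begin{equation}\label{eqn-partial}
\phi_a(k)=\sum_j\frac{N_a(\xi_j^{-1})}{\prod_{i\ne j}(1-\xi_i/\xi_j)}\ \xi_j^k .
\end{equation}
The term $j=1$ is the formal limit $\phi_a(\infty)$.

For the reflection $s_0$ we need other coordinates. Put $Y=tx_0$ and, for $m\ge1$,
\begin{gather*}
\partial_a(m)=\phi_a(m)-\phi_a(m-1),\qquad g_a(m)=\partial_a(m)-Y\partial_a(m+1),\\
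g_\emptyset=(1-Y)u_0-Y\sum_a\partial_a(1).
\end{gather*}
Suppose that $0\le k_a\le\infty$ and that $k_{a'}=0$ for $a'\ne a$. Telescoping gives
\begin{equation}\label{eqn-poisson}
(1-Y)\phi_a(k_a)=g_\emptyset+\sum_{a'}\sum_{m\ge1}g_{a'}(m)\,Y^{\max(0,\,m-k_{a'})}.
\end{equation}

\begin{Prop}\label{prop-local} \hfill
\begin{enumerate}
\item Each $N_a$ is invariant under the arm reflections. The coefficient of each power of $x_0$ in $N_a$ is a polynomial.
\item Term by term, $s_0(g_\emptyset)=g_\emptyset$ and $s_0(g_a(m))=x_0^mg_a(m)$. In particular, the monomials of $g_\emptyset$ satisfy $e'\ge e$, and those of $g_a(m)$ satisfy $e'\ge e+m$.
\item For $j\ge2$, the series $(1-Y\xi_j)N_a(\xi_j^{-1})$ is invariant under $s_0$, term by term.
\item We have $N_a\equiv1\pmod{tx_0}$.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) We have $1/(1-z)=(\psi_0-\psi_1)/(1-t)$. So $\Phi_a$ is a combination of the $\psi_m$, and for $1\le m<n_a$ the coefficient of $\psi_m$ is $-\lambda_{a,m}(u)/(1-t)$. The reflection $s_{a,m}$ fixes $\psi_j$ for $j\ne m$, and $s_{a,m}\psi_m-\psi_m=b(x_{a,m})E_m$. Thus applying an arm reflection $s_i$ to $\Phi_a$ has the effect of replacing $u$ by $s_i\cdot u=u$. A coefficient of $x_0^k$ is rational, with denominator as in Proposition \ref{prop-average}(2). The longest element of the arm Weyl group changes that denominator to a coprime one, so there is no denominator.

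(2) For $i\ne0$, equation \eqref{eqn-adm} gives $s_0(u_i)=x_0u_i$. Its component at $0$ says that $(1-Y)u_0+Y\sum_au_{a,1}$ is $s_0$-invariant. By \eqref{eqn-Phi}, $\partial_a(1)+u_{a,1}$ is a $\Z[t]$-linear combination of the $\xi_ju_{a,m}$ with $j\ge2$. Each $x_0\xi_ju_{a,m}$ is invariant, so $g_\emptyset$ is invariant. Next,
\begin{equation}\label{eqn-Psi}
\Psi_a(z):=\sum_{m\ge1}\partial_a(m)z^m=(1-z)\Phi_a-u_0=-\frac{t(1-z)}{1-t}\,u_{a,1}+(t-z)H_a ,
\end{equation}
where $H_a$ is linear in the $u_{a,m}$, $m\ge1$, with coefficients depending only on $t,z_2,\dots,z_{n_a}$. The series $\sum_mg_a(m)z^m$ is the part of $(1-Y/z)\Psi_a$ of positive degree in $z$. Extend $s_0$ by $z\mapsto z/x_0$. This fixes $z_2,\dots,z_{n_a}$ and $zu_{a,1}$, multiplies $H_a$ by $x_0$, and divides $(1-Y/z)(t-z)$ by $x_0$. Hence $\sum_mg_a(m)z^m$ is fixed. Finally, Proposition \ref{prop-average}(2) for $J=\{0\}$ allows only the denominator $1-tx_0$, and the symmetry excludes it. So the identities hold term by term.

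(3) By \eqref{eqn-partial},
\[ g_a(m)=\sum_{j\ge2}\frac{(1-Y\xi_j)N_a(\xi_j^{-1})}{\prod_{i\ge2,\,i\ne j}(1-\xi_i/\xi_j)}\ \xi_j^m . \]
Now use (2) and the linear independence of the sequences $\xi_j^m$.

(4) First put $x_0=0$. A polynomial in the variables of an arm that is invariant under the reflections of that arm is constant. So $u_0=1$, and $N_a$ is a symmetric Laurent polynomial in $z_1,\dots,z_{n_a}$ alone. The exponents of $z_{n_a}$ are nonnegative, so it is a polynomial. We have $(1-z)\Phi_a=1+\sum g_a(m)z^m$, and $g_a(m)$ is divisible by $x_{a,1}^m$ by (2). Hence $z_1$ does not occur in $N_a$, and by symmetry $N_a=1$.

Next put $t=0$, and write $N_a=1+\sum_{d\ge1}\eta_dz^d$. The polynomials $N_a$ and $1+\sum s_0(\eta_d)(z/x_0)^d$ agree at $0$, and by (3) they agree at $\xi_2^{-1},\dots,\xi_{n_a}^{-1}$. So $s_0(\eta_d)=x_0^d\eta_d$. With (1), this shows that $x^{d(\omega_0-\omega_{a,1})}\eta_d$ is $\hat W$-invariant. Its exponents have positive level, so $e$ is unbounded below on each of their orbits by \eqref{eqn-trans}. Since $\eta_d$ is a power series, it is zero.
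\end{proof}

\section{Calculating the Local Residue}

The residue of our global series will be the Euler product of
\[ R=\Big(g_\emptyset+\sum_{a}\sum_{m\ge1}g_a(m)t^m\Big)\Big|_{x_0=t}. \]
At $x_0=t$ we have $\sum_mg_a(m)t^m=(1-t)\Psi_a(t)+Y\partial_a(1)$, and $\Psi_a(t)=-tu_{a,1}$ by \eqref{eqn-Psi}. Hence
\begin{equation}\label{eqn-R}
R=-(1-t)\,\lambda_0(u)\big|_{x_0=t}.
\end{equation}
We write $R^\circ$ for $R$ when $u=u^\circ$. It is a power series over $\Z[t]$ in the arm variables, with constant term $1$.

\subsection{A Product Formula}

For $i\in I$, let $\Pi_i=\prod(1-tx^\gamma)$, taken over the $\gamma\in\Delta_+$ with $(\gamma,\alpha_i)=-1$.

\begin{Lem}\label{lem-move}
Let $0<|t|<1$, let $v$ be admissible, and put $L_i=\lambda_i(x^{\omega_0}v)$. On $x_i=t$, and for $j\ne i$, we have
\begin{align*}
(L_i\Pi_i)(s_jx)&=(L_i\Pi_i)(x)&&\text{if $j$ is not adjacent to $i$,}\\
(L_j\Pi_j)(s_is_jx)&=-\lambda_j(\mathbf e_i)\,t^{-1}x_j^{-1}\,(L_i\Pi_i)(x)&&\text{if $j$ is adjacent to $i$.}
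\end{align*}
\end{Lem}

\begin{proof}
Invariance gives $L_k(s_jx)=L_k(x)+\frac{x_j-1}{x_j-t}\lambda_k(\mathbf e_j)L_j(x)$ for all $k$. This proves the first formula. For the second, we apply it twice and use $(s_jx)_i=tx_j$:
\[
L_j(s_is_jx)=\frac{1-tx_j}{x_j-t}L_j+\frac{tx_j-1}{t(x_j-1)}\lambda_j(\mathbf e_i)\Big(L_i+\frac{x_j-1}{x_j-t}\lambda_i(\mathbf e_j)L_j\Big).
\]
The terms in $L_j$ cancel, because $\lambda_j(\mathbf e_i)\lambda_i(\mathbf e_j)=t$. Passing from $\Pi_i(x)$ to $\Pi_j(s_is_jx)$ replaces the root $\alpha_j$ by $-\alpha_i-\alpha_j$. So it replaces the factor $1-tx_j$ by $1-x_j^{-1}$.
\end{proof}

\begin{Prop}\label{prop-product}
On $x_0=t$ we have $R^\circ\Pi_0=\kappa(y,t)$, where $\kappa\in1+y\Z[t^{\pm1}][[y]]$ is holomorphic for $|y|<1$ and $0<|t|<1$.
\end{Prop}

\begin{proof}
Fix multiplicatively independent $y$ and $t$, and let $\mathbb S=\T_y\cap\{x_0=t\}$. This is a translate of a torus with character group $Q/(\Z\alpha_0+\Z\delta)$.

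Every $w$ that carries a simple root to a simple root is a product of the moves in Lemma \ref{lem-move}, with the lengths adding \cite{BH}. Apply this to $\tau_\mu$ with $\mu\in Q'$. On $\mathbb S$, the function $R^\circ\Pi_0$ is multiplied under $\tau_\mu$ by a nonzero constant times $x^{\omega_0-\tau_\mu^{-1}\omega_0-\sigma}$, where $\sigma$ is the sum in Lemma \ref{lem-perp}(1). By that lemma and \eqref{eqn-trans}, this monomial is constant on $\mathbb S$. So $R^\circ\Pi_0$ is an eigenfunction of every such $\tau_\mu$.

Its poles lie on the hypersurfaces $H_\beta=\{tx^\beta=1\}$ of $\mathbb S$, with $\beta>0$ and $\beta\notin\pm\alpha_0+\Z\delta$. Consider these hypersurfaces for roots of both signs. The roots project to vectors of norm $2$ or $3/2$ in $Q'\otimes\mathbb R$. So if $H_\beta$ and $H_{\beta'}$ have a common component, then $\beta'=\pm\beta+k\alpha_0+n\delta$. By independence, $\beta'=\beta$ or $\beta'=-\beta-2\alpha_0$, and the latter is not a root. Now a suitable $\tau_\mu$ moves $H_\beta$ to $H_{\beta-n\delta}$ with $\beta-n\delta<0$, along which there is no pole. Hence $R^\circ\Pi_0$ is holomorphic on $\mathbb S$.

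Distinct monomials on $\mathbb S$ have distinct systems of eigenvalues, so $R^\circ\Pi_0$ is a multiple of one monomial. For small $y$ it is close to $1$ on a compact torus in $\mathbb S$, so it is constant on $\mathbb S$. By the identity theorem it is a function of $y$ and $t$ alone. This function is holomorphic, since for no $(y,t)$ in the stated range does $D_t$ vanish identically on $\mathbb S$.
\end{proof}

\subsection{Normalization}

We do not evaluate $\kappa$. We show that it divides $u^\circ$ and that it has no negative powers of $t$.

\begin{Lem}\label{lem-unique}
Let $0<|t|<1$, and let $v$ be admissible on $\T_y$. If $\lambda_0(v)=0$ on $x_0=t$, then $v=0$.
\end{Lem}

\begin{proof}
By Lemma \ref{lem-move}, $\lambda_i(v)=0$ on $x_i=t$ for every $i$. Up to a monomial, $v(x)=M_i(x_i)v(s_ix)$, so $v$ has no pole along $tx_i=1$. If $\beta\in\Delta_+$ is not simple, choose $i$ with $0<s_i\beta<\beta$. The same identity and induction on the height show that $v$ has no pole along $tx^\beta=1$. So $v$ is holomorphic.

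Choose a compact torus $\mathcal K\subset\T_y$ on which $|x^\gamma|\ne|t|$ for all $\gamma\in\Delta$. The matrices $M_i(x^{-\gamma})$ are bounded on $\mathcal K$, uniformly in $\gamma$. Lemma \ref{lem-decay} now applies with $k=1$.
\end{proof}

\begin{Prop}\label{prop-kappa}
We have $\kappa\in\Z[t][[y]]$, and $D_tu^\circ/\kappa$ is holomorphic on $\mathcal X\times\{|t|<1\}$. The function $\kappa_0(y)=\kappa(y,0)$ has no zeros in $|y|<1$.
\end{Prop}

\begin{proof}
Fix $t\ne0$. If $u^\circ/\kappa$ had a pole along some $\T_y$, its leading coefficient would be a nonzero admissible vector on $\T_y$. By \eqref{eqn-R} and Proposition \ref{prop-product} it would satisfy the hypothesis of Lemma \ref{lem-unique}. So there is no such pole. Since $u_0^\circ=1$ at $x=0$, there is an $\varepsilon>0$ such that
\begin{equation}\label{eqn-nozero}
\kappa(y,t)\ne0\qquad\text{for }|y|<\varepsilon,\quad 0<|t|\le\tfrac12 .
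\end{equation}

Let $j_n\ge0$ be the order of the pole at $t=0$ of the coefficient $k_n(t)$ of $y^n$ in $\kappa$. For $r<1$ we have $|k_n(t)|\le C_rr^{-n}$ on $|t|=\frac12$. The coefficients of $k_n$ are integers, so $2^{j_n}\le C_rr^{-n}$. Hence $j_n=o(n)$. Also $|k_n(t)|\le C_rr^{-n}|2t|^{-j_n}$ for $|t|\le\frac12$.

Suppose some $j_n$ is positive. Then $\sigma=\max j_n/n$ is positive and is attained finitely often. As $t\downarrow0$, the function $\kappa(t^\sigma w,t)$ of $w$ converges locally uniformly to a nonconstant polynomial. By Hurwitz's theorem this contradicts \eqref{eqn-nozero}. So $\kappa\in\Z[t][[y]]$, and $\kappa$ is holomorphic on the unit bidisc.

No component of $\{\kappa=0\}$ has $t$ constant, because $\kappa(0,t)=1$. So the first paragraph shows that $D_tu^\circ/\kappa$ is holomorphic in all the variables. At $t=0$ its entry at the node $0$ is $1/\kappa_0$.
\end{proof}

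From now on we take $u=(\kappa_0/\kappa)u^\circ$. The results of Section 2 apply to it, $D_tu$ is holomorphic on $\mathcal X\times\{|t|<1\}$, and
\begin{equation}\label{eqn-Rfinal}
R=\kappa_0(y)/\Pi_0 .
\end{equation}
Nothing in this construction depends on $q$.

\section{Defining the Multiple Dirichlet Series}

\subsection{The Definition}

Let $\nu$ run over the places of $F$, and put $q_\nu=q^{\deg\nu}$. For a series $E(x,t)$ we write $E^{(\nu)}=E(x^{\deg\nu},q_\nu^{-1})$. The zeta function of $F$ is
\[ \zeta(z)=\prod_\nu(1-z^{\deg\nu})^{-1}=\frac1{(1-z)(1-qz)} . \]
For $f\in\mathbb P^1(F)$, let $k_{1,\nu}(f)$, $k_{2,\nu}(f)$ and $k_{3,\nu}(f)$ be the multiplicities with which $f$ takes the values $0$, $\infty$ and $1$ at $\nu$. At most one of them is nonzero. Put $\phi_\nu(f)=\phi_a(k_{a,\nu}(f))^{(\nu)}$ for that $a$, and $\phi_\nu(f)=u_0^{(\nu)}$ if all three vanish.

\begin{Def}\label{def-Z}
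We set $Z^*=Z+\sum_{a=1}^3\sum_{j=1}^{n_a}Z_{a,j}$, where
\[
Z=\sum_{f\in F\setminus\{0,1\}}(x_0/q)^{\deg f}\prod_\nu\phi_\nu(f),\qquad
Z_{a,j}=\prod_{i\ne j}\zeta(\xi_{a,i}/\xi_{a,j})\prod_\nu N_a(\xi_{a,j}^{-1})^{(\nu)} .
\]
\end{Def}

By Proposition \ref{prop-local}, these are power series in $x_0$. Their coefficients are rational functions of the arm variables, and those of $Z$ are polynomials.

\begin{Rmk}\label{rmk-forms}
Consider nonzero triples $(p_1,p_2,p_3)$ of binary forms of degree $N$ over $\mathbb F_q$ with sum zero, up to scalars. They correspond to pairs $(f,G)$ with $\deg f+\deg G=N$, where $f=-p_1/p_2$ and $G$ is the divisor of common zeros. If no $p_a$ is zero, let $H(p_1,p_2,p_3)$ be the product over $\nu$ of the coefficient of $(x_0/q)^{G_\nu\deg\nu}$ in $\phi_\nu(f)$. Then
\[ Z=\sum H(p_1,p_2,p_3)\,(x_0/q)^N. \]
By Proposition \ref{prop-local}(4), $\phi_a(k)$ reduces at $x_0=0$ to the complete symmetric polynomial of degree $k$ in the $\xi_{a,j}$. So for coprime triples, $H$ is the generating function of the factorizations of each $p_a$ into $n_a$ factors.
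\end{Rmk}

\subsection{Functional Equations}

The reflection $s_0$ comes from Eisenstein series on $GL_2$. Let $B=(B_1,B_2,B_3)$ be effective divisors with disjoint supports and total degree $|B|$. Let $E_B(x_0)=\sum(x_0/q)^N$, summed over the nonzero triples of Remark \ref{rmk-forms} in which each $p_a$ vanishes on $B_a$. In terms of $(f,G)$,
\begin{equation}\label{eqn-EB}
E_B=\sum_{f\in\mathbb P^1(F)}(x_0/q)^{\deg f}\prod_\nu\left(\frac{Y^{\max_a(0,\,B_{a,\nu}-k_{a,\nu}(f))}}{1-Y}\right)^{(\nu)} .
\end{equation}

\begin{Lem}\label{lem-Eis}
The series $E_B^\flat=(1-qx_0)(1-x_0/q)E_B$ is a polynomial. It satisfies $E_B^\flat(x_0^{-1})=x_0^{-|B|}E_B^\flat(x_0)$ and $E_B^\flat(1/q)=(q+1)q^{-|B|}$.
\end{Lem}

\begin{proof}
The triples of degree $N$ are the sections of $V(N)$, where $V\subset\mathcal O^2$ has colength $|B|$. Write $V\cong\mathcal O(-m_1)\oplus\mathcal O(-m_2)$ with $m_1\le m_2$ and $m_1+m_2=|B|$. Summing $(x_0/q)^N(q^{h^0(V(N))}-1)/(q-1)$ gives
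\[ E_B^\flat=q^{-m_1}\,\frac{x_0^{m_1}(1-qx_0)+x_0^{m_2}(q-x_0)}{1-x_0}. \qedhere \]
\end{proof}

To clear denominators, put
\[ \mathcal D=\prod_{\beta\in\Delta_+}(1-qx^\beta)(1-x^\beta)(1-x^\beta/q),\qquad\text{so that}\quad s_i\mathcal D=-x_i^{-3}\mathcal D . \]
Let $\mathcal H$ be the space of Laurent series $G$ in $x_0$, with Laurent polynomials in the arm variables as coefficients, such that $x^{-3\rho+2\omega_0}G$ is anti-invariant under $\hat W$ term by term. By the symmetry under $s_0$, such a series has only finitely many terms with $e'$ below any bound. So we may substitute $x_0=1/q$ in it.

\begin{Prop}\label{prop-FE}
We have $\mathcal DZ^*\in\mathcal H$, and at $x_0=1/q$,
\begin{equation}\label{eqn-res}
\mathcal DZ^*=\frac{(q+1)\,\mathcal D}{(1-qx_0)(1-x_0/q)}\ \prod_\nu\kappa_0(y^{\deg\nu})\prod_{\substack{\gamma\in\Delta_+\\(\gamma,\alpha_0)=-1}}\zeta(x^\gamma/q).
\end{equation}
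\end{Prop}

\begin{proof}
The product $\mathcal D$ clears the denominators of each $Z_{a,j}$. We must show that the arm reflections fix $Z^*$ and that $s_0$ multiplies it by $x_0^2$.

The reflection $s_{a,1}$ multiplies $x_0$ by $x_{a,1}$ and $\phi_a(k)$ by $x_{a,1}^{-k}$, and it fixes the weights of the other arms. Since $\sum_\nu k_{a,\nu}(f)\deg\nu=\deg f$, it fixes each term of $Z$. So do the other arm reflections. They all permute the $Z_{a,j}$.

For $s_0$, let $g_B$ be the product over $\nu$ of $g_a(B_{a,\nu})^{(\nu)}$ if $\nu$ lies in $B_a$, and of $g_\emptyset^{(\nu)}$ if it lies in none of them. The series $Z_{a,1}=\prod_\nu\phi_a(\infty)^{(\nu)}$ supply the terms $f=0,\infty,1$ missing from $Z$. Hence \eqref{eqn-poisson} and \eqref{eqn-EB} give
\begin{equation}\label{eqn-unfold}
Z+\sum_aZ_{a,1}=\sum_Bg_BE_B .
\end{equation}
All monomials of $g_B$ have $e'\ge|B|$, so the sum converges formally. Each $g_BE_B^\flat$ is $s_0$-invariant by Proposition \ref{prop-local}(2) and Lemma \ref{lem-Eis}. So \eqref{eqn-unfold} transforms by $x_0^2$. For $j\ge2$ we have
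\[
Z_{a,j}=q^{-1}\xi_j^2\ \zeta(\xi_j/q)\,\zeta(x_0\xi_j/q)\prod_{i\ge2,\,i\ne j}\zeta(\xi_i/\xi_j)\ \prod_\nu\big((1-Y\xi_j)N_a(\xi_j^{-1})\big)^{(\nu)} .
\]
The denominators of these zeta factors divide $\mathcal D$. The reflection $s_0$ interchanges $\xi_j$ and $x_0\xi_j$, so $Z_{a,j}$ transforms by $x_0^2$ by Proposition \ref{prop-local}(3).

This expression also shows that $\mathcal DZ_{a,j}$ vanishes at $x_0=1/q$ for $j\ge2$. At $x_0=1/q$ we have
\[ \sum_Bg_BE_B^\flat=(q+1)\sum_Bg_Bq^{-|B|}=(q+1)\prod_\nu R^{(\nu)}, \]
and \eqref{eqn-res} follows from \eqref{eqn-Rfinal}.
\end{proof}

\section{Meromorphic Continuation}

We now show that the functional equations and the residue together determine $Z^*$.

\begin{Lem}\label{lem-inj}
An element of $\mathcal H$ that vanishes at $x_0=1/q$ is zero.
\end{Lem}

\begin{proof}
The weight $\Lambda_2=3\rho-2\omega_0$ has positive level. So $\mathcal H$ has a finite basis over $\C((y))$ consisting of the series
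\[ \Theta_\lambda=\sum_{w\in\hat W}\sgn(w)x^{\Lambda_2-w\lambda}, \]
where $\lambda$ runs over the regular dominant weights in $\Lambda_2+Q$ modulo $\Z\delta$. They converge on $\mathcal X^\times$. Their restrictions to any $\T_y$ are linearly independent, because their supports are disjoint modulo $\Z\delta$.

Put $x_0=1/q$ and collect terms by their classes in $Q/(\Z\alpha_0+\Z\delta)$. We get a matrix of holomorphic functions of $y$, with one row for each $\lambda$. If the lemma fails, all its maximal minors vanish. Then, for every $y$, some nonzero combination $\Theta$ of the $\Theta_\lambda$ on $\T_y$ vanishes along $x_0=1/q$.

Choose $y$ multiplicatively independent of $q$, so that $\mathcal D$ has simple zeros on $\T_y$. By anti-invariance, $\Theta$ vanishes along $qx^\beta=1$ and along $x^\beta=1$ for all $\beta\in\Delta$. So $v=\Theta/\mathcal D$ is holomorphic on $\T_y$. It satisfies $v(wx)=x^{2(\omega_0-w^{-1}\omega_0)}v(x)$, and Lemma \ref{lem-decay} gives $v=0$. This is a contradiction.
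\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The weight $\Lambda$ has level $h'>0$. So the sum defining $\Omega$ converges to a meromorphic function on $\mathcal X^\times$, and $\mathcal D\Omega\in\mathcal H$. Anti-invariance removes the poles along $x^\beta=1$.

Only the terms with $w\in W'$ have a pole along $qx_0=1$. By Lemma \ref{lem-perp}(2), they add up to $qD'/\big((1-qx_0)D\big)$. The positive real roots outside $\Delta'$ are $\alpha_0$, the roots $\pm\alpha_0+n\delta$ with $n\ge1$, and the pairs $\gamma$, $\gamma+\alpha_0$ with $\gamma\in\Delta_+$ and $(\gamma,\alpha_0)=-1$. So at $x_0=1/q$,
\[
(1-qx_0)(1-x_0/q)\,\Omega=\frac{q+1}{\prod_{n\ge1}(1-qy^n)(1-y^n)(1-y^n/q)}\prod_{\substack{\gamma\in\Delta_+\\(\gamma,\alpha_0)=-1}}\zeta(x^\gamma/q).
\]
Define
\[ \m(y)=\prod_\nu\kappa_0(y^{\deg\nu})\ \prod_{n\ge1}(1-qy^n)(1-y^n)(1-y^n/q). \]
By Proposition \ref{prop-FE}, $\mathcal D(Z^*-\m\Omega)$ lies in $\mathcal H$ and vanishes at $x_0=1/q$. Lemma \ref{lem-inj} gives \eqref{eqn-main}.

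For any $N$, write $\kappa_0=\prod_{n\le N}(1-y^n)^{-c_n}\cdot\tilde\kappa$ with $c_n\in\Z$ and $\tilde\kappa=1+O(y^{N+1})$. By Proposition \ref{prop-kappa}, $\tilde\kappa$ is holomorphic and has no zeros in the unit disc. So its Euler product converges to a function without zeros for $|y|^{N+1}<1/q$. The other factors contribute $\prod_{n\le N}\zeta(y^n)^{c_n}$. This proves the assertions about $\m$.

The residue along $qx_0=1$ is not zero, and $\hat W$ is transitive on $\Delta$. So each hypersurface $qx^\beta=1$ is a pole. The hypersurfaces $qx_0y^n=1$ accumulate at every point with $|y|=1$.
\end{proof}

\begin{Rmk}\label{rmk-genus}
Over a curve of genus $g$, the factor $x_0^2$ in the functional equation becomes $x_0^{2-2g}$, and the proof of Lemma \ref{lem-inj} fails for $g\ge1$. Altering the local factors at many places has a similar effect. This is why we do not sieve out the correction weights in the next section.
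\end{Rmk}

\section{Divisor Sums and the Eighth Moment}

\subsection{Ternary Divisor Sums}

Set all arm variables equal to $1$. For a coprime triple, the weight $H$ of Remark \ref{rmk-forms} is then $d_{n_1}(p_1)d_{n_2}(p_2)d_{n_3}(p_3)$, where $d_n$ now denotes the $n$-fold divisor function.

\begin{Cor}
There are functions $R_k(N)$, polynomial on each residue class modulo $k$, such that for all $K\ge1$ and $\theta>1/(K+1)$,
\[
\sum_{\substack{p_1+p_2+p_3=0\\ \deg p_a=N}}H(p_1,p_2,p_3)=\sum_{k=1}^Kq^{(1+1/k)N}R_k(N)+O\big(q^{(1+\theta)N}\big).
\]
\end{Cor}

\begin{proof}
We have $Z=\m\Omega-\sum Z_{a,j}$. Fix $r<1$. By Proposition \ref{prop-local}(4) and Lemma \ref{lem-Euler}, the Euler product in $Z_{a,j}$ is holomorphic for $|x_0|<r$ and arm variables near $1$. The coefficients of $Z$ and of $\m\Omega$, as series in $x_0$, are holomorphic there. By Lemma \ref{lem-remove}, when the arm variables equal $1$ the difference $Z-\m\Omega$ is holomorphic for $|x_0|<1$. On this line the poles of $\m\Omega$ satisfy $qx_0^k=1$ for some $k\ge1$. Now apply Cauchy's theorem.
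\end{proof}

\subsection{The Weights on Characters}

From now on $(n_1,n_2,n_3)=(4,4,2)$. Put $\beta_0=\alpha_{3,1}$ and $X=x_{3,1}$. The other nodes form a diagram $J$ of type $A_7$, with Weyl group $W_J$ and variables $x_J$. Note that $y=X^2$ when $x_J=1$. Let
\[ z_j=\xi_{1,j}z,\qquad z'=Y/z,\qquad z_j'=\xi_{2,j}z',\qquad \vartheta=N_3(1/X). \]
By \eqref{eqn-Phi}, $\partial_3(k)=\vartheta X^k$ for $k\ge1$.

Consider a local field with residue field of size $1/t$, maximal ideal $\mathfrak p$ and uniformizer $\pi$. Define a function on its multiplicative group as follows. It equals $\phi_1(k)z^k$ in valuation $k>0$ and $\phi_2(k)z'^k$ in valuation $-k<0$. On the units it equals $u_0+\sum_{k\ge1}\partial_3(k)\mathbf 1_{1+\mathfrak p^k}$. Give the units volume $1$. Then the integral of this function is $\mathcal G_0/\prod_j(1-z_j)(1-z_j')$, where
\[
\mathcal G_0=\prod_{j=1}^4(1-z_j)(1-z_j')\ \Big(\Phi_1(z)+\Phi_2(z')-u_0+\mathcal G_1\Big),\qquad
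\mathcal G_m=\vartheta\sum_{k\ge m}\frac{(tX)^k}{1-t}\quad(m\ge1).
\]
Twisting by an unramified character $\chi$ replaces $z$ by $\chi(\pi)z$. The integral against a character of conductor exponent $m\ge1$ is $\mathcal G_m$.

\begin{Lem}\label{lem-pure}
We have $\vartheta\in1+tX\Z[t][[x]]$ and $\mathcal G_0\in1+tX\Z[[t,x]][z,z']$.
\end{Lem}

\begin{proof}
By Proposition \ref{prop-local}(4), all the terms that involve $X$ are divisible by $t$. So it suffices to show that both series equal $1+O(X)$.

By \eqref{eqn-Phi}, $\vartheta=-(1-tX)u_{3,1}/X$. By \eqref{eqn-adm}, $u_{3,1}/X$ is $W_J$-invariant. As in Proposition \ref{prop-local}(1), its part of each degree in $X$ is a finite sum. In degrees $-1$ and $0$ the exponents are $\beta-\beta_0$ and $\beta$, with $\beta\ge0$ supported on $J$. Each $W_J$-orbit has an antidominant element. For that element $(\beta,\alpha_i)\le0$ for all $i\in J$, which forces $\beta=0$. Since $-\beta_0$ is not antidominant, the part of degree $-1$ vanishes and the part of degree $0$ is constant. Setting $x_0=0$ shows that $\vartheta=1+O(X)$.

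Now put $X=0$. Then $\mathcal G_0$ is a formal sum of monomials in the $z_j$ and $z_j'$, symmetric in each set of four variables. The exponents of $z_4$ and $z_4'$ are nonnegative, so all the exponents are. By \eqref{eqn-poisson},
\[ \mathcal G_0=\prod_{j\ge2}(1-z_j)(1-z_j')\ \Big(g_\emptyset+\sum_{m\ge1}g_1(m)z^m+\sum_{m\ge1}g_2(m)z'^m\Big). \]
By Proposition \ref{prop-local}(2), this is invariant under $(z_1,z_1')\mapsto(t/z_1',t/z_1)$, with the other six variables fixed. So $z_1$ and $z_1'$ do not occur, and $\mathcal G_0=1$ by symmetry.
\end{proof}

Let $\chi\in\mathfrak X_\n$, and let $m_\nu$ be its conductor exponent at $\nu$. Let $\varphi$ be Euler's function, and let $[X^k]$ denote the coefficient of $X^k$. We define
\begin{equation}\label{eqn-weight}
c_\n(\chi)=\varphi(\n)\prod_\nu\,[X^{\n_\nu}]\,\mathcal G_{m_\nu},
\end{equation}
where the factor at $\nu$ is evaluated at $x_J=1$, $t=q_\nu^{-1}$ and, if $m_\nu=0$, at $z=\chi(\pi_\nu)q_\nu^{-1/2}$. By Lemma \ref{lem-pure}, a place with $\n_\nu=m_\nu$ contributes $1$ to $c_\n(\chi)$. A place with $\n_\nu=1$ and $m_\nu=0$ contributes a factor bounded by an absolute constant.

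\subsection{Proving the Asymptotic Expansion}

Write $\mathcal M(n)$ for the left side of the formula in Theorem \ref{thm-eight}.

\begin{Prop}\label{prop-moment}
The series $\sum_{n\ge1}\mathcal M(n)X^n-\m(X^2)\,\Omega|_{x_J=1}$ converges for $|X|<1$.
\end{Prop}

\begin{proof}
Globally we put $z'=x_0/(qz)$, and at $\nu$ we raise all variables to the power $\deg\nu$. The product of the local functions above is a function on the id\`eles, and its sum over $F^\times$ is $Z+Z_{3,1}$. Expand each local function in powers of its own variable $X^{\deg\nu}$, and index the terms of the product by effective divisors $\n$. By Lemma \ref{lem-pure}, the term $\n$ is invariant under the units congruent to $1$ modulo $\n$. It is integrable when $x_J$, $z$ and $z'$ are small. Fourier inversion on the id\`ele class group gives
\begin{equation}\label{eqn-Fourier}
Z+Z_{3,1}=(q-1)\sum_\chi\frac1{2\pi i}\oint\ \prod_{j=1}^4\mathcal L(z_j,\chi)\mathcal L(z_j',\bar\chi)\ \prod_\nu\mathcal G_{m_\nu}^{(\nu)}\ \frac{dz}z .
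\end{equation}
Here $\chi$ runs over the characters modulo unramified twists, $\mathcal L(q^{-s},\chi)=L(s,\chi)$, and $\mathcal G_0^{(\nu)}$ is twisted by $\chi_\nu$. Only finitely many characters and places contribute to each power of $X$. By Proposition \ref{prop-average}(2), the coefficient of that power is a rational function of $x_J$.

Let $\mathcal M(x_J,X)$ be the right side of \eqref{eqn-Fourier} with $x_J$ near $1$ and the contour $|z|=q^{-1/2}$. Its coefficients are holomorphic in a fixed neighborhood of $x_J=1$. For $\n\ne0$ the group $\mathfrak X_\n$ consists of $\varphi(\n)/(q-1)$ circles. So $[X^n]\mathcal M(1,X)=\mathcal M(n)$ for $n\ge1$.

If $\chi$ is ramified, then $\mathcal L(z,\chi)$ is a polynomial and the choice of contour does not matter. For the trivial character, $\mathcal L=\zeta$. The original contour encloses $0$ and the poles of the $\zeta(z_j')$. The new one encloses $0$ and the points $z_j'=1$ and $qz_j=1$. Hence, for generic $x_J$ near $1$, the difference $Z^*-\mathcal M(x_J,X)$ is a linear combination of the following terms:
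\begin{enumerate}
\item the residues of the integrand of the trivial character at $qz_j=1$ and at $qz_j'=1$;
\item the series $Z_{1,j}$ and $Z_{2,j}$;
\item the series $Z_{3,2}=\zeta(1/X)\prod_\nu\vartheta^{(\nu)}$.
\end{enumerate}
At $z_j=1$ we have $\mathcal G_0=N_1(\xi_{1,j}^{-1})\prod_k(1-z_k')$, and similarly at $z_j'=1$. So each term in (1) and (2) is a rational function of $x_J$ times $\prod_\nu\mathcal G_0^{(\nu)}$, evaluated with $(z,z')$ near $(1,1/q)$ or $(1/q,1)$.

Fix $r<1$. By Lemmas \ref{lem-pure} and \ref{lem-Euler}, these Euler products and the one in (3) are holomorphic for $|X|<r$ and $x_J$ near $1$. The factor $\zeta(1/X)$ is holomorphic for $|X|<1$. By Theorem \ref{thm-main}, the coefficients of $Z^*=\m\Omega$ as a series in $X$ are holomorphic in a fixed neighborhood of $x_J=1$. Lemma \ref{lem-remove} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-eight}]
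In $|X|<1$, the poles of $\m(X^2)\Omega|_{x_J=1}$ satisfy $qX^k=1$ for some $k\ge1$. Proposition \ref{prop-moment} and Cauchy's theorem give the expansion, with $P_1$ coming from $X=1/q$. It remains to find the leading term of $P_1$.

The roots with coefficient $1$ at $\beta_0$ form one $W_J$-orbit of $70$ elements, the weights of $\bigwedge^4\C^8$. Let $\Gamma$ be the set of the $16$ positive roots supported on $J$ that involve $\alpha_0$. The element $w_1=s_0s_{3,1}$ satisfies $w_1\alpha_0=\beta_0$ and $\Lambda-w_1\Lambda=\beta_0$, and it keeps the roots of $\Delta_+'$ positive. By Lemma \ref{lem-perp}(2), the terms of $\m\Omega$ with $w\alpha_0=\beta_0$ add up to
\[ \frac{qX\,\m(y)\,w_1(D')}{(1-qX)\,D}=\frac{A(x)}{(1-qX)\prod_{\gamma\in\Gamma}(1-x^\gamma)} . \]
Here $A$ is holomorphic at $(x_J,X)=(1,1/q)$. Its value $A_0$ there is positive, because $\m$ is real and has no zeros or poles on $[0,q^{-2}]$. The other terms that are singular near $X=1/q$ are the images of this one under $W_J$, up to monomials in $x_J$. So for generic $x_J$ near $1$, the $70$ poles contribute to the coefficient of $X^n$ the amount
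\[ q^n\sum_{\sigma\in S_8/(S_4\times S_4)}\frac{x^{n(\sigma\beta_0-\beta_0)}A_\sigma(x_J)}{\prod_{\gamma\in\Gamma}(1-x^{\sigma\gamma})}, \]
where $A_\sigma$ is holomorphic and $A_\sigma(1)=A_0$.

This sum is a contour integral around $X=1/q$, so it is holomorphic at $x_J=1$. Put $x_J=\exp(\varepsilon s)$ with $s$ generic, and take the constant term in $\varepsilon$. We obtain a polynomial in $n$ of degree at most $16$, and its coefficient of $n^{16}$ does not change if each $A_\sigma$ is replaced by $A_0$. After this replacement, the sum is $A_0$ times a monomial times the character of $GL_8$ with highest weight $(n,n,n,n,0,0,0,0)$. Its value at $1$ is
\[ A_0\prod_{i,j=1}^4\frac{n+i+j-1}{i+j-1}. \]
Hence $P_1$ has degree $16$, with leading coefficient $24024\,A_0/16!$.
\end{proof}

\appendix

\section{Convergence of Euler Products}

\begin{Lem}\label{lem-Euler}
Let $E(v)=1+\sum c_\gamma v^\gamma$ be a Laurent series in finitely many variables with integer coefficients, absolutely convergent near a point $v_0$. Suppose that there is a $\theta<1$ with $|v_0^\gamma|\le\theta/q$ whenever $c_\gamma\ne0$. Then $\prod_\nu E(v^{\deg\nu})$ converges absolutely and uniformly near $v_0$.
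\end{Lem}

\begin{proof}
Choose $\theta<\theta'<1$. On a small neighborhood of $v_0$, the series $\sum|c_\gamma v^\gamma|$ converges uniformly and is at most some $C$. The $c_\gamma$ are integers, so all but finitely many of the monomials that occur are at most $\theta'/q$ in absolute value there. After shrinking the neighborhood, all of them are. Then $|E(v^d)-1|\le C(\theta'/q)^{d-1}$, and there are at most $2q^d$ places of degree $d$.
\end{proof}

In Section 6, the variable $t$ equals $1/q$, one variable $X$ or $x_0$ equals $r<1$, and the other $x_i$ equal $1$. The product $D_t$ has no zeros on a slightly larger polydisc, so the series for $u$ converges absolutely there. Only nonnegative powers of $X$ or $x_0$ occur, so the same bounds hold on the whole disc of radius $r$.

\begin{Lem}\label{lem-remove}
Let $c_n(s)$ and $p(s)\not\equiv0$ be holomorphic on a ball $U$ with center $s_0$. If $p(s)\sum c_n(s)X^n$ is holomorphic on $U\times\{|X|<r\}$, then $\sum c_n(s_0)X^n$ converges for $|X|<r$.
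\end{Lem}

\begin{proof}
In a complex line through $s_0$, choose a small circle about $s_0$ on which $p$ has no zeros. For $r'<r$ we have $c_n=O(r'^{-n})$ uniformly on this circle. The maximum principle gives the same bound at $s_0$.
\end{proof}

\end{document}
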